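\documentclass{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\bL}{\mathbf L}
\newcommand{\bR}{\mathbf R}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fz}{\mathfrak z}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\vreg}{\mathrm{vreg}}
\DeclareMathOperator{\Ad}{Ad}
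\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{displaytheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[The Harish-Chandra system of an arbitrary algebraic group]{The Harish-Chandra system and unitary characters\\ of arbitrary algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be any complex linear algebraic group and $I$ a two-sided ideal of its enveloping algebra. We prove that the differential equations for a class function killed by $I$ form a holonomic system if and only if $I$ lies in finitely many primitive ideals. For an arbitrary primitive ideal, the system becomes holonomic after multiplication by a larger ideal, and there is a finite nonempty set of associated character sheaves. We then prove that every irreducible unitary representation of a real algebraic group is determined by a holonomic regularized character, and that its ordinary character is holonomic whenever it exists. On jet groups, the system of a generic primitive ideal is the de Rham form of the sheaf studied by Lusztig and by Bezrukavnikov and Chan.
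\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The character theory of reductive groups in characteristic zero rests on one system of differential equations: a character is invariant under conjugation and is an eigenvector for the center of the enveloping algebra. Harish-Chandra derived his regularity theorem from these equations \cite{HC65}. They form a holonomic system \cite{HK,Ho}, and the same finiteness condition under the center characterizes Lusztig's character sheaves \cite{Lu85} among simple equivariant $D$-modules \cite{Gi,MV}.

Lusztig proposed extending character sheaves to non-reductive groups, in particular to the jet groups $G_r$ \cite{Lu06}. In the $\ell$-adic setting, this was carried out for unipotent groups by Boyarchenko and Drinfeld \cite{BD}, for solvable groups by Deshpande \cite{De17}, and for generic data on $G_r$ by Bezrukavnikov and Chan \cite{BC}, who point to general non-reductive groups as a hard open problem. See \cite{Lu26} for a survey. These theories proceed by constructing the sheaves. They leave open what should replace Harish-Chandra's equations.

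This paper answers that question for every linear algebraic group over $\CC$, and applies the answer to every irreducible unitary representation of every real algebraic group. We work with $D$-modules and distributions throughout, and make no assertion about finite fields. Section \ref{subsec:intro system} concerns the equations, Section \ref{subsec:intro sheaves} the sheaves, and Section \ref{subsec:intro real} the characters.

\subsection{The Harish-Chandra system}\label{subsec:intro system}

Let $G$ be a connected complex linear algebraic group and let $I$ be a two-sided ideal of $U(\fg)$, acting on functions by right-invariant differential operators. Its \textit{Harish-Chandra system} is
\begin{equation}\tag{$\star$}\label{eq:system}
  M_I = D(G)\big/\big(D(G)\cdot\ad\fg + D(G)\cdot I\big).
\end{equation}
The two obvious generalizations of the reductive theorem are false. It is not enough to fix a central character: for the first jet group of $\mathrm{SL}_2$, every class function pulled back from $\mathrm{SL}_2$ has the same one. Nor is it enough to take $I$ primitive: for the group of maps $x\mapsto ax+b$ the zero ideal is primitive, and every function of $a$ solves $M_0$.

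\begin{displaytheorem}[\ref{thm:criterion}]\label{intro:criterion}
The system $M_I$ is holonomic if and only if $I$ is contained in only finitely many primitive ideals. For every primitive ideal $P$, there is an ideal $J\supsetneq P$ such that $J\cdot 1\subset M_P$ generates a holonomic module.
\end{displaytheorem}

In particular $M_I$ is holonomic for every maximal ideal, and on any real form of $G$ the invariant distributions killed by such an ideal form a finite-dimensional space (Corollary \ref{cor:finite dimension}).

In the reductive case, the symbols of the defining equations cut out a Lagrangian because there are finitely many nilpotent orbits. This argument is unavailable in general. For the first jet group of $\mathrm{SL}_2$, the equations have the same symbols for all central characters, including the bad one above. We instead regard an equivariant $D$-module as a Harish-Chandra bimodule, as is done for reductive groups in \cite{BFO}, and study its associated primes. The main step (Theorem \ref{thm:key}) says that \textit{an equivariant $D$-module with a primitive associated prime has a nonzero holonomic submodule}. One then applies this to the quotient of $M_I$ by its largest holonomic submodule.

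\subsection{Character sheaves}\label{subsec:intro sheaves}

Call a simple conjugation-equivariant $D$-module on $G$ a \textit{character sheaf} if it has a primitive associated prime (Definition \ref{def:character sheaf}). Holonomicity is not part of the definition. For connected reductive groups, one recovers Lusztig's character sheaves, with arbitrary monodromy, by \cite{Gi,MV}.

\begin{displaytheorem}[\ref{thm:key}]\label{intro:sheaves}
Character sheaves are holonomic. Each primitive ideal is associated to at least one of them, and to only finitely many. They are parametrized by pairs consisting of a coadjoint orbit $G\nu$ of unipotent type and a character sheaf on the reductive quotient of the stabilizer of $\nu$.
\end{displaytheorem}

The parametrization uses auxiliary choices, and we do not prove that it is independent of them. On $G_r$ the theorem needs no genericity hypothesis. When $P$ is generic, $M_P$ is itself simple and is the intermediate extension that appears in \cite[\S7]{BC} (Theorem \ref{thm:jets}).

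Our induction has the shape of Mackey theory, in the form given to it by Duflo \cite{Du82}, who introduced the forms of unipotent type. Its effect on prime ideals (Proposition \ref{prop:bimodules}(c)) goes back to \cite{Du82,MR}, and its use for sheaves parallels \cite{BD,De16,BC}. What we add is a single functor that performs the reduction on ideals and on $D$-modules at once. This lets us control modules that are not known in advance to be holonomic, including along the boundaries of non-closed orbits.

\subsection{Relation to unitary characters}\label{subsec:intro real}

Now let $G$ be defined over $\RR$. An irreducible unitary representation $\pi$ of $G(\RR)$ is \textit{of trace class} if $\pi(\varphi)$ is a trace class operator for every test density $\varphi$. For non-reductive groups this often fails (see \cite{BE}), so we also consider regularized characters.

\begin{displaytheorem}[\ref{thm:regularized}, \ref{thm:trace class}]\label{intro:real}
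Let $\pi$ be any irreducible unitary representation of $G(\RR)$. There is an ideal $J\subset U(\fg)$ with $\pi(J)\neq0$ such that for every $u\in J$, the formula
\[
  \Theta_{\pi,u}(\varphi)=\tr\big(\pi(u)\pi(\varphi)\big)
\]
defines a holonomic generalized function. If $\pi(u)\neq0$, then $\Theta_{\pi,u}$ determines $\pi$. If $\pi$ is of trace class, one may take $J=U(\fg)$; that is, the character of $\pi$ is holonomic.
\end{displaytheorem}

Thus the analytic wave front set of a character lies in a conic Lagrangian algebraic subvariety of $T^*G$, and the character is real analytic outside a proper algebraic subset. Local integrability, the other half of Harish-Chandra's theorem, already fails for the Heisenberg group.

The closest earlier results concern existence of characters and formulas near the identity. Pedersen \cite{Pe} and Charbonnel \cite{Ch} studied the existence of smooth characters of Lie groups, and the idea of regularizing by an element of the enveloping algebra comes from that literature. Khalgui \cite{Kh} proved Kirillov's formula for suitable orbits of maximal dimension. Theorem \ref{intro:real} holds on the whole group and imposes no condition on $\pi$.

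\section{Notation}

From now on $G$ is a complex linear algebraic group, possibly disconnected, and $U=U(\fg)$. A \textit{vector subgroup} is a closed commutative unipotent subgroup. Except in the phrases ``prime ideal'' and ``primitive ideal'', an \textit{ideal} of $U$ is a $G$-stable two-sided ideal. Stability is automatic if $G$ is connected. We write $M[I]$ for the set of elements of a left module $M$ killed by $I$.

For $x\in\fg$, define vector fields on $G$ by
\[
  \bL(x)\varphi(g)=\tfrac{d}{dt}\big|_{0}\varphi(e^{-tx}g),\qquad
  \bR(x)\varphi(g)=\tfrac{d}{dt}\big|_{0}\varphi(ge^{-tx}).
\]
They extend to a homomorphism $\bL$ and an anti-homomorphism $\bR$ from $U$ to the ring $D(G)$ of differential operators. Their images commute, so every $D(G)$-module is a $U$-bimodule. The derivative of conjugation is $\ad x=\bL(x)-\bR(x)$. If $\Ad(g)u=\sum_ic_i(g)u_i$ with $c_i\in\cO(G)$, then
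\begin{equation}\label{eq:left right}
  \bR(u)=\sum_ic_i\,\bL(u_i),
\end{equation}
and there is a symmetric formula for $\bL(u)$. Hence an element of a $D(G)$-module is killed by an ideal on the left if and only if it is killed by that ideal on the right.

\subsection{Brief glossary}\mbox{}

\noindent
\begin{tabular}{ll}
$\HC(G)$, $\cC(G)$ & Harish-Chandra bimodules, equivariant $D(G)$-modules\\
$\Ass(M)$, $\Pi(P)$ & associated primes of $M$, character sheaves attached to $P$\\
$V$, $\Omega=G\lambda$, $H$ & a normal vector subgroup, an orbit in $\fv^*$, the stabilizer of $\lambda$\\
$\Phi$, $\Res$ & reduction of bimodules, reduction of $D$-modules\\
$(G,Z,\zeta)$ & a marked group\\
$L_\nu$ & the reductive quotient of the stabilizer $G(\nu)$ of $\nu\in\fg^*$
\end{tabular}

\section{Definitions}

\subsection{$D$-modules}

We use Kashiwara's equivalence and the following facts; see \cite{HTT} for the first three and \cite[\S4]{Ka89} for the last. All varieties here are smooth and equidimensional, and TDO means an algebra of twisted differential operators.
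\begin{enumerate}[label=(D\arabic*)]
\item A finitely generated module $M$ over a TDO $\cD$ on an affine variety $X$ is holonomic if and only if $\Ext^i(M,\cD)=0$ for $i\neq\dim X$. So holonomicity depends only on the ring $\cD$.
\item Holonomic modules have finite length and are preserved by direct and inverse images. A simple holonomic module on an open subset has a unique simple extension, its intermediate extension, and this is holonomic.
\item If $M$ is coherent and $X^\circ\subset X$ is open, every holonomic submodule of $M|_{X^\circ}$ is the restriction of a holonomic submodule of $M$ \cite[Proposition 3.1.7]{HTT}.
\item An equivariant TDO on a homogeneous space is determined, together with its moment map, by the values of the moment map at one point on the Lie algebra of the stabilizer.
\end{enumerate}

We make ``value'' precise. Let $x$ lie in the Lie algebra of the stabilizer of $p\in X$, let $\theta\in\cD$ be its image under the moment map, and let $\fm_p$ be the ideal of $p$. Define scalars $\theta^*$ and $\theta^!$ by $\theta-\theta^*\in\fm_p\cD$ and $\theta-\theta^!\in\cD\fm_p$. The value in (D4) is $\theta^*$. Moving the coefficients of $\theta$ past the derivatives gives
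\begin{equation}\label{eq:two values}
  \theta^!=\theta^*+\tr(x\,|\,T_pX).
\end{equation}
Suppose that $p$ lies in an invariant smooth closed subvariety with ideal $\fa$. The TDO on this subvariety that acts on $M/\fa M$ has the same $\theta^*$. The one that acts on $M[\fa]$ has the same $\theta^!$.

\subsection{Primitive ideals}

We use the following theorems.
\begin{enumerate}[label=(P\arabic*)]
\item Every prime ideal of $U$ is an intersection of primitive ideals. A prime ideal $P$ is primitive if and only if it is locally closed in the prime spectrum, if and only if the center of $\Frac(U/P)$ is $\CC$ \cite{Di,Di77,Mo}.
\item If $\fg$ is reductive, a prime ideal is primitive if and only if it contains a maximal ideal of the center. Each maximal ideal of the center lies in finitely many primitive ideals \cite[\S8.5]{Di}. Every primitive ideal is the annihilator of a simple highest weight module \cite{Du77}.
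\end{enumerate}

A proper ideal $P$ is \textit{$G$-prime} if $J_1J_2\subset P$ implies $J_1\subset P$ or $J_2\subset P$ for all ideals $J_1,J_2$. Equivalently, $P$ is the intersection of a finite $G$-orbit of prime ideals. It is \textit{$G$-primitive} if these are primitive. The space of $G$-primes is the quotient of the prime spectrum by the finite group $\pi_0(G)$. By (P1), its locally closed points are the $G$-primitive ideals.

\subsection{Bimodules and character sheaves}

Let $\HC(G)$ be the category of $U$-bimodules with a compatible rational action of $G$ whose derivative is $b\mapsto xb-bx$. A $G$-stable left or right submodule of such a bimodule is a subobject. Let $\cC(G)$ be the category of $D(G)$-modules with a rational action of $G$, compatible with conjugation, whose derivative is $\ad$. There is a forgetful functor $\cC(G)\to\HC(G)$. The module \eqref{eq:system} lies in $\cC(G)$, and $\Hom(M_I,M)=M[I]^G$.

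\begin{definition}[associated primes]
A nonzero $B\in\HC(G)$ is \textit{$P$-critical} if every nonzero subobject of $B$ has left annihilator $P$. For $M\in\HC(G)$, let $\Ass(M)$ be the set of $P$ for which $M$ has a $P$-critical subobject.
\end{definition}

\begin{lemma}\label{lem:Ass}
\mbox{}
\begin{enumerate}[label=(\alph*)]
\item Associated primes are $G$-prime, and every nonzero object has one. If $P$ is $G$-prime, then $U/P$ is $P$-critical.
\item If $M'\subset M$, then $\Ass(M)\subset\Ass(M')\cup\Ass(M/M')$.
\item If $M$ has countable dimension, then $\Ass(M)$ is countable.
\end{enumerate}
\end{lemma}

\begin{proof}
If $B$ is $P$-critical, $J_1J_2\subset P$ and $J_2\not\subset P$, then $J_1$ kills $J_2B\neq0$, so $J_1\subset P$. A nonzero subobject with maximal annihilator is critical. The last claim in (a) restates the definition of a $G$-prime. For (b), a critical subobject either meets $M'$ or embeds in $M/M'$. By (b) and induction, critical subobjects for distinct primes are linearly independent, which gives (c).
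\end{proof}

\begin{definition}[character sheaves]\label{def:character sheaf}
For a $G$-primitive ideal $P$, let $\Pi(P)$ be the set of isomorphism classes of simple $M\in\cC(G)$ with $P\in\Ass(M)$. The members of the sets $\Pi(P)$ are the \textit{character sheaves} on $G$.
\end{definition}

\begin{definition}[unipotent type \cite{Du82}]
A form $\nu\in\fg^*$ is \textit{of unipotent type} if there is an algebraic subalgebra $\fb\subset\fg$ which is coisotropic for $\nu([\,\cdot\,,\cdot\,])$ and has a reductive Levi factor $\fr\subset\fg(\nu)\cap\ker\nu$.
\end{definition}

Our inductions run over \textit{marked groups} $(G,Z,\zeta)$, where $Z$ is a central vector subgroup of dimension at most one and $\zeta\colon\fz\to\CC$ is injective. Any group is marked by $Z=1$. Let $\fm_\zeta\subset\Sym\fz$ be the ideal of $\zeta$, put $U_\zeta=U/\fm_\zeta U$, and let $\cC(G)_\zeta$ consist of the objects on which $\fm_\zeta$ acts locally nilpotently.

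\section{Reduction along a vector subgroup}\label{sec:reduction}

Let $V\subset G$ be a normal vector subgroup and put $S=\Sym\fv=\cO(\fv^*)\subset U$. Fix $\lambda\in\fv^*$, with stabilizer $H$ and orbit $\Omega$. Let $\fm,\fa,\fd\subset S$ be the radical ideals of $\lambda$, of $\overline\Omega$, and of $\partial\Omega=\overline\Omega\smallsetminus\Omega$. Put
\[
  V_0=\exp(\ker\lambda),\qquad G'=H/V_0,\qquad Z'=V/V_0.
\]
Then $(G',Z',\lambda)$ is a marked group, and $U'_\lambda:=U(\fg')_\lambda=U(\fh)/\fm U(\fh)$. In this section we pass from $G$ to $G'$ for bimodules, for $D$-modules, and for coadjoint orbits.

\subsection{Bimodules}

A $G$-prime $P$ \textit{lies over} $\Omega$ if $P\cap S=\fa$. Equivalently, $P\supset\fa$ and $P\not\supset\fd$, so this is a locally closed condition.

\begin{lemma}\label{lem:one orbit}
Every $G$-primitive ideal lies over some orbit.
\end{lemma}

\begin{proof}
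We may assume that $G$ is connected and $P$ is primitive. Then $P\cap S$ is prime among $G$-stable ideals of $S$, hence prime. The elements of $U/P$ killed on the left by some element of $S\smallsetminus P$ form a $G$-stable right ideal, hence an ideal. It is finitely generated as a right ideal, so a single element of $S\smallsetminus P$ kills it. It is therefore zero, since $P$ is prime. The same holds on the other side, so $\Frac(S/(P\cap S))\subset\Frac(U/P)$. The $G$-invariants of this field are central, hence constant by (P1). By Rosenlicht's theorem, the zero set of $P\cap S$ has a dense orbit.
\end{proof}

Let $B\in\HC(G)$ be killed by $\fa$ on both sides. The left action of $S$ makes $B$ an equivariant quasi-coherent sheaf on $\overline\Omega$. Call $B$ \textit{negligible} if $B|_\Omega=0$. Equivariant sheaves on $\Omega$ are equivalent to rational $H$-modules through the fiber at $\lambda$, so $B\mapsto B/\fm B$ is exact. This fiber is a $(U(\fh),U)$-bimodule. Define
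\[
  \Phi(B)=\{b\in B/\fm B: b\,\fm=0\}.
\]
This is a $U'_\lambda$-bimodule and an object of $\HC(G')$.

\begin{lemma}\label{lem:induced}
Multiplication $\Phi(B)\otimes_{U(\fh)}U\to B/\fm B$ is bijective.
\end{lemma}

\begin{proof}
For $y\in\fv$, right multiplication by $y-\lambda(y)$ on $F=B/\fm B$ equals $-\ad y$, which is locally nilpotent. Thus $F$ is the union of the subspaces $F_n=\{b:b\,\fm^{n+1}=0\}$, and $F_n\,\fg\subset F_{n+1}$. Since $\fa$ kills $F$ and $\overline\Omega$ is smooth at $\lambda$, right multiplication gives maps
\[
  F_0\otimes\Sym^n(\fg/\fh)\longrightarrow F_n/F_{n-1}\longrightarrow\Hom(\Sym^nT_\lambda^*\Omega,F_0),
\]
of which the second is injective. The composite sends $b\otimes x_1\cdots x_n$ to the map $s\mapsto(\ad x_1\cdots\ad x_n\,s)(\lambda)\,b$. It is bijective because $\fg/\fh\cong T_\lambda\Omega$. Hence the first map is bijective, and the lemma follows from the Poincar\'e--Birkhoff--Witt theorem.
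\end{proof}

It follows that $\Phi$ is exact and kills exactly the negligible objects. Also $\Phi(U/\fa U)=U'_\lambda$. For an ideal $J\supset\fa$ of $U$, write $\Phi(J)$ for the ideal $\Phi(J/\fa U)$ of $U'_\lambda$. The image of $J$ in $U/\fm U$ is then $\Phi(J)U$.

\begin{proposition}\label{prop:bimodules}
\mbox{}
\begin{enumerate}[label=(\alph*)]
\item Every subobject of $\Phi(B)$ is $\Phi(B')$ for some subobject $B'\subset B$.
\item We have $\Phi(BJ)=\Phi(B)\Phi(J)$ for every ideal $J\supset\fa$.
\item The map $P\mapsto\Phi(P)$ is a bijection from the $G$-primes over $\Omega$ to the $G'$-primes of $U'_\lambda$. For ideals $J\supset\fa$, we have $J\subset P$ if and only if $\Phi(J)\subset\Phi(P)$. Moreover, $P$ is $G$-primitive if and only if $\Phi(P)$ is $G'$-primitive.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For a subobject $E\subset\Phi(B)$, the $H$-submodule $EU$ of the fiber defines an equivariant subsheaf of $B|_\Omega$. Its largest extension to $\overline\Omega$ is
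\[
  B'=\{b\in B: gb\bmod\fm B\text{ lies in }EU\text{ for all }g\in G\}.
\]
This is a $G$-stable right submodule with fiber $EU$, so $\Phi(B')=E$.

(b) The fiber of $BJ$ is $\Phi(B)UJ=\Phi(B)J=\Phi(B)\Phi(J)U$.

(c) Let $P$ lie over $\Omega$ and suppose $\Phi(J)\subset\Phi(P)$. Then $(J+P)/P$ is negligible and finitely generated as a right module. So $(\fd U)^nJ\subset P$ for some $n$, and $J\subset P$. With (a) and (b), this shows that $\Phi(P)$ is $G'$-prime and determines $P$.

Conversely, given a $G'$-prime $Q$, let $P\supset\fa$ be the largest ideal with $\Phi(P)=Q$. It is $G$-prime by (b). It does not contain $\fd$, because $Q$ is proper. Our bijection matches closed subsets with closed subsets, so it is a homeomorphism between locally closed subsets of the two spectra. It therefore preserves locally closed points.
\end{proof}

We identify ideals of $U'_\lambda$ with their preimages in $U(\fg')$.

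\subsection{$D$-modules}\label{subsec:Fourier}

Put $\bar G=G/V$ and $\bar H=H/V$. Since $\bar G$ is affine, the $V$-torsor $G\to\bar G$ has a section $\kappa$ with $\kappa(1)=1$. Identify $G$ with $\fv\times\bar G$ by $(y,q)\mapsto\exp(y)\kappa(q)$. Fourier transform in the first variable gives an isomorphism
\[
  D(G)\cong D(X),\qquad X=\fv^*\times\bar G,
\]
under which $\cO(X)=\bL(S)\otimes\cO(\bar G)$. Left and right translations preserve this subalgebra, and hence the order filtration of $D(X)$. So $D(X)$ is a $(G\times G)$-equivariant TDO for the action $(a,b)(\xi,q)=(a\xi,aqb^{-1})$, with moment map $(x,x')\mapsto\bL(x)-\bR(x')$. For $y\in\fv$, formula \eqref{eq:left right} shows that $\bL(y)$ and $\bR(y)$ are the functions $\xi(y)$ and $\xi(\Ad(q)y)$.

Let $\cC(G)_{\overline\Omega}$ consist of the objects supported on $\overline\Omega\times\bar G$, and put $X^\circ=(\fv^*\smallsetminus\partial\Omega)\times\bar G$.

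\begin{proposition}\label{prop:Dmodules}
The category of $G$-equivariant $D_{X^\circ}$-modules supported on $\Omega\times\bar G$ is equivalent to $\cC(G')_\lambda$. The equivalence and its inverse preserve holonomicity. Composing with restriction to $X^\circ$ gives a functor $\Res\colon\cC(G)_{\overline\Omega}\to\cC(G')_\lambda$ such that
\[
  (\Res M)[\fm_\lambda]\cong\Phi(M[\fa])\qquad\text{in }\HC(G').
\]
\end{proposition}

\begin{proof}
We compose three equivalences, each of which preserves and reflects holonomicity. The first is Kashiwara's equivalence $M\mapsto M[\fa]$ for the smooth closed subvariety $\Omega\times\bar G\subset X^\circ$. Since $\Omega\times\bar G=G\times^H\bar G$, the fiber over $\lambda$ gives a second equivalence, with $H$-equivariant modules over a TDO on $\bar G$.

On such a module $V$ acts rationally, and the derivative of this action at $y\in\fv$ is the function $\lambda(y)-\lambda(\Ad(q)y)$. So these functions act locally nilpotently. They generate the ideal of $\bar H$, since stabilizers are reduced in characteristic zero. Thus every such module is supported on $\bar H$, and our third equivalence is Kashiwara's for $\bar H\subset\bar G$. The composite is $M\mapsto\Phi(M[\fa])$, with values in $H$-equivariant modules over a TDO $\cD$ on $\bar H$.

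All the subvarieties used are stable under $H\times H$. So $\cD$ is $(H\times H)$-equivariant, with moment map induced by $\bL$ and $\bR$. We determine it by (D4). On $\fv\times0$ the moment map is $\lambda$. Let $x\in\fh$, let $\theta=\bL(x)-\bR(x)$, and write $\tau(E)=\tr(x|E)$. In linear coordinates $y_i$ on $\fv$, the vector field $\theta$ is
\[
  -\sum_i\Big(\sum_ja_{ij}y_j+b_i(q)\Big)\partial_{y_i}+\bar\theta,
\]
where $(a_{ij})=\ad x|_\fv$, $b_i(1)=0$, and $\bar\theta$ is a vector field on $\bar G$ vanishing at $1$. Substituting $-\partial_{y_i}=\xi_i$ and $y_j=\partial_{\xi_j}$ gives $\theta^*=\tau(\fv)$ at $(\lambda,1)\in X$. By \eqref{eq:two values} and the remarks after it, the successive values at this point are
\[
\begin{array}{c|cccc}
 & X & \Omega\times\bar G & \bar G & \bar H\\ \hline
\theta^* & \tau(\fv) & -\tau(\fg/\fh) & -\tau(\fg/\fh) & 0\\
\theta^! & \tau(\fg/\fv) & \tau(\fg/\fv) & \tau(\fh/\fv) & \tau(\fh/\fv).
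\end{array}
\]
So the moment map of $\cD$ has value $0$ on the diagonal.

Now apply the same construction to $(G',Z',\lambda)$, where the orbit is a point. It shows that $E\mapsto E[\fm_\lambda]$ is an equivalence from $\cC(G')_\lambda$ to equivariant modules over a TDO on $\bar H$ with the same values. By (D4) this TDO is $\cD$, with the same maps $\bL$ and $\bR$. Finally, $V_0$ is connected and its moment map is zero, so equivariance for $H$ and for $G'$ mean the same thing.
\end{proof}

\begin{corollary}\label{cor:transfer}
Let $P$ lie over $\Omega$, put $Q=\Phi(P)$, and let $M\in\cC(G)_{\overline\Omega}$.
\begin{enumerate}[label=(\alph*)]
\item If $P\in\Ass(M)$, then $Q\in\Ass(\Res M)$. The converse holds if $M$ has no nonzero section supported on $\partial\Omega\times\bar G$.
\item If $\Res M$ has a nonzero holonomic subobject, so does $M$.
\item If $U(\fg')/Q$ embeds in an object of $\cC(G')$, then $U/P$ embeds in an object of $\cC(G)$.
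\end{enumerate}
\end{corollary}

\begin{proof}
(a) Left and right annihilators agree inside $D$-modules. Let $B\subset M[\fa]$ have no nonzero negligible subobject. For $B'\subset B$ and $J\supset\fa$, we have $B'J=0$ if and only if $\Phi(B')\Phi(J)=0$. By Proposition \ref{prop:bimodules}, $B$ is therefore $P$-critical if and only if $\Phi(B)$ is $Q$-critical. The hypothesis on $B$ holds if $B$ is $P$-critical, since $P$ contains no power of $\fd$. It holds for every $B$ under the assumption of the converse.

(b) By (D3), applied to a suitable coherent submodule, and by (D1), $M$ has a nonzero holonomic $D(G)$-submodule. Every $D(G)$-submodule is stable under $G^\circ$, so the sum of its $G$-translates is still holonomic.

(c) We may suppose that $U(\fg')/Q\subset\Res M$, where $M$ is the direct image of its restriction to $X^\circ$. The image of $1$ is an $H$-invariant vector in the fiber of $M[\fa]$. It is the value at $\lambda$ of a $G$-invariant section over $\Omega$, that is, of some $b\in M[\fa]^G$. The annihilator $J$ of $b$ satisfies $\Phi(J)=Q$, so $J\subset P$ and $P/J$ is negligible. But $M[\fa]$ has no nonzero negligible subobject. Hence $J=P$.
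\end{proof}

\subsection{Coadjoint orbits}

The next lemma and Lemma \ref{lem:terminal orbits} are contained in \cite[Chapter I]{Du82}. We include the short proofs.

\begin{lemma}\label{lem:orbits}
Restriction $\nu\mapsto\nu'=\nu|_\fh$ induces a bijection between the coadjoint orbits of $G$ and of $G'$ that contain an extension of $\lambda$. We have $L_\nu\cong L_{\nu'}$, and $\nu$ is of unipotent type if and only if $\nu'$ is.
\end{lemma}

\begin{proof}
The orthogonal of $\fv$ for $\nu([\,\cdot\,,\cdot\,])$ is $\fh$. Hence $V$ acts transitively on the extensions of $\nu'$ to $\fg$. This gives the bijection and the equality $H(\nu')=G(\nu)V$, and so $L_\nu\cong L_{\nu'}$.

If $(\fb,\fr)$ shows that $\nu$ is of unipotent type, then $((\fb\cap\fh)+\fv,\fr)$ does so for $\nu'$. Indeed, the orthogonal of this subalgebra lies in $(\fb+\fv)\cap\fh=(\fb\cap\fh)+\fv$. Conversely, a pair $(\fb',\fr')$ in $\fh$ for $\nu'$ has $\fb'\supset\fh(\nu')=\fg(\nu)+\fv$, so $\fb'$ is coisotropic in $\fg$. After conjugation by $H(\nu')^\circ$ we have $\fr'\subset\fg(\nu)$.
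\end{proof}

\section{The terminal case}

Call a marked group $(G,Z,\zeta)$ \textit{terminal} if its unipotent radical $N$ has center $Z$ and $N/Z$ is commutative. In this section we treat reductive groups and reduce terminal groups to them.

\begin{lemma}\label{lem:dichotomy}
If $(G,Z,\zeta)$ is not terminal, there is a normal vector subgroup $V\supsetneq Z$. If $G$ and $Z$ are defined over $\RR$, then $V$ can be chosen over $\RR$.
\end{lemma}

\begin{proof}
If the center of $N$ is larger than $Z$, take it. Otherwise $N$ has nilpotency class $c\geq3$. The $(c-1)$st term of its lower central series is then commutative and not central, and we take its product with $Z$.
\end{proof}

For such a $V$, the groups of Section \ref{sec:reduction} satisfy $\dim G'/Z'=\dim H/V<\dim G/Z$.

\subsection{Reductive groups}

\begin{proposition}\label{prop:reductive}
Let $G$ be reductive and let $P$ be $G$-primitive.
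\begin{enumerate}[label=(\alph*)]
\item If $M\in\cC(G)$ is generated by finitely many elements of $M[P]$, then $M$ is holonomic.
\item The map $U/P\to M_P$ is injective.
\item The set $\Pi(P)$ is finite.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) This is the classical argument. Filter $M$ using a finite-dimensional $G$-stable generating subspace of $M[P]$. Since $P$ contains an ideal of finite codimension in the center, the characteristic variety lies in $\{(g,\xi)\in G\times\fg^*:\xi\text{ nilpotent},\ g\xi=\xi\}$. Each of the finitely many nilpotent orbits contributes a piece of dimension $\dim G$.

(b) Let $P_0$ be one of the primitive ideals whose intersection is $P$. By (P2) it is the annihilator of a simple highest weight module $E$. Grade $E=\bigoplus_{n\geq0}E_n$ so that $E_0$ is the highest weight line and a root vector for $\alpha$ has degree $-\langle\alpha,2\rho^\vee\rangle$. Using diagonal blocks, define $\chi(u)=\sum_nz^n\tr(u|E_n)\in\CC(\!(z)\!)$. For $t=(2\rho^\vee)(z)\in G(\CC(\!(z)\!))$ we have $\chi(ux)=\chi(\Ad(t)(x)\,u)$.

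By \eqref{eq:left right}, the functional $c\,\bL(u)\mapsto c(t)\chi(u)$ on $D(G)$ therefore factors through $M_P$. So $\chi$ vanishes on the annihilator $J$ of $1\in M_P$. If $J\not\subset P_0$, then $JE_0=E$, and some $\chi(u)$ with $u\in J$ has nonzero constant term. Hence $J\subset P_0$ for each $P_0$.

(c) Among the Harish-Chandra bimodules for $G^\circ$ killed on both sides by a fixed ideal of finite codimension in the center, the finitely generated ones have finite length, and there are finitely many simple ones \cite{BG}. By induction from $G^\circ$, the same holds for $G$. So each $M\in\Pi(P)$ contains one of finitely many simple bimodules $B$ killed by $P$, and is a quotient of $D(G)\otimes_{U\otimes U^{\mathrm{op}}}B$. This module has finite length by (a).
\end{proof}

\subsection{Splitting off the Weyl algebra}

Let $(G,Z,\zeta)$ be terminal. Write $G=L\ltimes N$ with $L$ reductive, and $\fn=W\oplus\fz$ with $W$ stable under $L$. Then $A=U(\fn)/\fm_\zeta U(\fn)$ is the Weyl algebra of the symplectic space $W$. Symmetrized quadratic elements give an $L$-equivariant Lie algebra map $\omega\colon\fl\to A$ with $[\omega(x),a]=[x,a]$ for $a\in A$. The map $x\mapsto x-\omega(x)$ identifies $U_\zeta$ with $U(\fl)\otimes A$. Since $A$ is central simple, $Q\mapsto Q\otimes A$ is a bijection on ideals, and it matches $L$-primitive ideals with $G$-primitive ideals.

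\begin{proposition}\label{prop:Heisenberg}
There is an equivalence $\cC(G)_\zeta\to\cC(L)$, $M\mapsto E$, such that $M[\fm_\zeta]\cong E\otimes A$ as bimodules. The module $M$ is holonomic if and only if $E$ is, and $\Ass(M)=\{Q\otimes A:Q\in\Ass(E)\}$.
\end{proposition}

\begin{proof}
By the proof of Proposition \ref{prop:Dmodules}, $M\mapsto M[\fm_\zeta]$ identifies $\cC(G)_\zeta$ with equivariant modules over a TDO $\cD$ on $G/Z$. The functions $\cO(L)=\cO(G/N)$ and the operators $\bL(x-\omega(x))$ define a homomorphism $D(L)\to\cD$. Its image commutes with $\bL(A)$ and $\bR(A)$, so we obtain
\[
  D(L)\otimes A\otimes A^{\mathrm{op}}\longrightarrow\cD.
\]
Write points of $G/Z$ as $\exp(w)\ell$. For $w'\in W$, formula \eqref{eq:left right} shows that the image contains the function $\zeta([w,\Ad(\ell)w'])$. So it contains $\cO(G/Z)$ and $\bL(\fg)$, and the map is surjective. It is injective because the source is simple on each component of $L$. The element $x-\omega(x)$ is fixed by $N$ and depends $L$-equivariantly on $x$. Hence \eqref{eq:left right} also shows that $\bR(x-\omega(x))$ is the operator $\bR(x)$ of $D(L)$.

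The elements $\ad w$ span a Lagrangian subspace of the generators of the Weyl algebra $A\otimes A^{\mathrm{op}}$. By Kashiwara's equivalence, any $A$-bimodule $B$ on which they act locally nilpotently equals $B^N\otimes A$. Applied to $M[\fm_\zeta]$, this gives the equivalence. Applied to its subobjects in $\HC(G)$, it gives the statement about $\Ass$. The statement about holonomicity follows from (D1), since $A$ is a holonomic $A\otimes A^{\mathrm{op}}$-module.
\end{proof}

\begin{lemma}\label{lem:terminal orbits}
The forms $\nu$ of unipotent type that extend $\zeta$ make up one orbit, and $L_\nu\cong L$.
\end{lemma}

\begin{proof}
Each $N$-orbit of extensions of $\zeta$ contains a unique $\nu$ vanishing on $W$, and then $G(\nu)=L(\nu|_\fl)Z$. If $\nu|_\fl=0$, the pair $(\fg,\fl)$ shows that $\nu$ is of unipotent type. Conversely, if $\nu$ is of unipotent type, so is $\nu|_\fl$, by means of $(\fb+\fn)\cap\fl$. It remains to show that a form of unipotent type on $\fl$ is zero.

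Identify $\fl^*$ with $\fl$ by the trace form of a faithful representation. Let $s+e$ be the Jordan decomposition of the form, and write $\fb=\fr\oplus\fu$ with $\fu$ the unipotent radical. Then $\fr$ is a reductive factor of the centralizer of $s+e$, so $s\in\fr$ and $e\in\fu$. Now $\fu$ is orthogonal to $\fb$ for the trace form, which is nondegenerate on $\fr$. Since $s+e$ is orthogonal to $\fr$, we get $s=0$. If $e\neq0$, choose $h$ with $[h,e]=2e$. Then $\langle e,[h,\fb]\rangle=0$, so $h\in\fb$ by coisotropy. But $\fr$ commutes with $e$ and $\fu$ acts nilpotently, a contradiction.
\end{proof}

\section{Holonomicity of the Harish-Chandra system}

We now combine the two reductions.

\begin{theorem}\label{thm:key}
Let $G$ be any complex linear algebraic group and let $P$ be $G$-primitive.
\begin{enumerate}[label=(\alph*)]
\item If $M\in\cC(G)$ and $P\in\Ass(M)$, then $M$ has a nonzero holonomic subobject. In particular, character sheaves are holonomic.
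\item The bimodule $U/P$ embeds in an object of $\cC(G)$.
\item The set $\Pi(P)$ is finite and nonempty.
\item The character sheaves on $G$ are in bijection with the pairs consisting of an orbit $G\nu$ of unipotent type and a character sheaf on $L_\nu$.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove the theorem for marked groups by induction on $\dim G/Z$. Thus $P\supset\fm_\zeta$, and in (d) we consider sheaves in $\cC(G)_\zeta$ and forms extending $\zeta$. The terminal case follows from Propositions \ref{prop:reductive} and \ref{prop:Heisenberg} and Lemma \ref{lem:terminal orbits}. For nonemptiness in (c), note that on a reductive group $M_P$ has finite length and contains $U/P$, and apply Lemma \ref{lem:Ass}(b).

Otherwise fix $V$ as in Lemma \ref{lem:dichotomy}. By Lemma \ref{lem:one orbit}, $P$ lies over an orbit $\Omega=G\lambda$ with $\lambda|_\fz=\zeta$. By Proposition \ref{prop:bimodules}, $Q=\Phi(P)$ is $G'$-primitive. For (a), replace $M$ by its subobject of sections supported on $\overline\Omega\times\bar G$, which contains $M[P]$. Then (a) and (b) follow from Corollary \ref{cor:transfer} and the induction hypothesis.

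A member of $\Pi(P)$ is simple and holonomic, lies in $\cC(G)_{\overline\Omega}$, and is nonzero on $X^\circ$. By Proposition \ref{prop:Dmodules} and (D2), $\Res$ is a bijection from the objects with these properties to the simple holonomic objects of $\cC(G')_\lambda$. By Corollary \ref{cor:transfer}(a), it carries $\Pi(P)$ onto $\Pi(Q)$. This proves (c).

A character sheaf determines $\Omega$, since $\overline\Omega$ is its support as an $S$-module. Hence the set of character sheaves in $\cC(G)_\zeta$ is the disjoint union, over $\Omega$, of the sets of character sheaves in the categories $\cC(G')_\lambda$. Lemma \ref{lem:orbits} gives the same decomposition of the parameters, and (d) follows.
\end{proof}

A finitely generated $M\in\cC(G)$ is noetherian, so it has a largest holonomic submodule $M^\hol$. This is a subobject, and $M/M^\hol$ has no nonzero holonomic submodule. Theorem \ref{thm:key}(a) therefore gives the following.

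\begin{corollary}\label{cor:no primitive}
If $M\in\cC(G)$ is finitely generated, no associated prime of $M/M^\hol$ is $G$-primitive. In particular, for $G$-primitive $P$, every $P$-critical sub-bimodule of $M$ has nonzero intersection with $M^\hol$.
\end{corollary}

\begin{theorem}\label{thm:criterion}
The module $M_I$ is holonomic if and only if $I$ lies in finitely many primitive ideals. For every $G$-primitive $P$, there is an ideal $J\supsetneq P$ with $J\cdot1\subset M_P^\hol$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:key}(b), $U/P$ embeds in $M_P$. So the last assertion follows from Corollary \ref{cor:no primitive}.

Suppose that $I$ lies in finitely many primitive ideals. A prime ideal containing $I$ is a finite intersection of primitive ideals by (P1), so it is primitive. If $M_I/M_I^\hol$ were nonzero, the bimodule generated by $1$ would have an associated prime containing $I$. This contradicts Corollary \ref{cor:no primitive}.

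Conversely, suppose that $M_I$ is holonomic. Restricting to $G^\circ$, we may assume that $G$ is connected. For each primitive $P\supset I$, the quotient $M_P$ contains $U/P$. So $P$ is associated to one of the finitely many composition factors of $M_I$. By Lemma \ref{lem:Ass}(c), there are only countably many such $P$.

We conclude by a standard countability argument. Suppose that some non-primitive prime ideal contains $I$. Choose a maximal one, $P_1$, and put $R=U/P_1$. Then $R$ has countably many prime ideals. Every nonzero ideal of $R$ contains a finite product of nonzero primes; list these products as $J_1,J_2,\dots$. Each central element $z$ of $\Frac R$ satisfies $zJ_n\subset R$ for some $n$. For fixed $n$, these $z$ embed in $R$ by multiplication with a nonzero element of $J_n$. So the center of $\Frac R$ is a field of countable dimension over $\CC$, and equals $\CC$. This contradicts (P1).

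Thus every prime ideal containing $I$ is locally closed. If there were infinitely many, choose $P_2\supset I$ maximal among the ideals that lie in infinitely many prime ideals. It is prime. Since it is locally closed, the intersection of the prime ideals strictly containing it is larger than $P_2$, and this contradicts maximality.
\end{proof}

\begin{corollary}\label{cor:finite dimension}
Let $G$ be defined over $\RR$, and let $I$ lie in finitely many primitive ideals. Then the conjugation-invariant generalized functions on $G(\RR)$ killed by $I$ form a finite-dimensional space.
\end{corollary}

\begin{proof}
They are hyperfunction solutions of $M_I$. The space of these is the cohomology, in degree $\dim G$ and with supports in the semi-algebraic set $G(\RR)$, of the holomorphic solution complex of $M_I$. That complex is algebraically constructible by Kashiwara's theorem \cite[\S4.7]{HTT}.
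\end{proof}

\section{Generic character sheaves on jet groups}

In this section only, $G$ is connected reductive with maximal torus $T$ and Weyl group $W$, and $G_r=G(\CC[\epsilon]/\epsilon^{r+1})$ with $r\geq1$. Let $\mu\in\ft_r^*$ be \textit{generic}, meaning that $\mu(\epsilon^r\alpha^\vee)\neq0$ for all roots $\alpha$. The Verma module $E$ of $\fg_r$ with highest weight $\mu$ is then simple \cite{Wi}. Let $P$ be its annihilator.

Let $G_{r,\vreg}$ and $T_{r,\vreg}$ be the preimages of the regular semisimple loci of $G$ and $T$. Consider the maps
\[
  T_{r,\vreg}\xleftarrow{\ p_1\ }T_{r,\vreg}\times G_r/T_r\xrightarrow{\ p_2\ }G_{r,\vreg},
\]
where $p_1$ is the projection and $p_2(t,hT_r)=hth^{-1}$ is a $W$-torsor. Let $\cO e^{-\mu}$ be the multiplicative rank-one connection on $T_r$ attached to $-\mu$.

\begin{theorem}\label{thm:jets}
The module $M_P$ is simple and is the only member of $\Pi(P)$. It is the intermediate extension of $p_{2*}p_1^*\cO e^{-\mu}$.
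\end{theorem}

\begin{proof}
Follow the induction of Theorem \ref{thm:key} for $P$, starting with $V=\ker(G_r\to G_{r-1})$. The first orbit is a regular semisimple orbit in $\fg^*$. It is closed, and its stabilizer is connected and solvable with maximal torus $T$. By Lemmas \ref{lem:orbits} and \ref{lem:terminal orbits}, all the forms $\lambda$ that occur are obtained by restricting a single $\nu\in\fg_r^*$. Since $\nu|_\fv$ is regular semisimple, the stabilizer of $\nu$ is conjugate to $T_r$. So at each later step a maximal torus fixes $\lambda$. The orbit of $\lambda$ is then an orbit of a unipotent group, hence closed, and the final reductive group is $T$.

When $\partial\Omega$ is empty, $\Res$ is an equivalence, and the fiber at $\lambda$ identifies $M[P]^G$ with $(\Res M)[Q]^{G'}$. So $\Res$ sends $M_P$ to $M_Q$. The same is true of the equivalence in Proposition \ref{prop:Heisenberg}. On $T$, the system of a primitive ideal $Q$ is a rank-one connection and is the only member of $\Pi(Q)$. This proves the first assertion.

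As in Proposition \ref{prop:reductive}(b), the formal traces $u\mapsto\tr(ut^{-1}|E)$ define a $D$-linear map from the restriction of $M_P$ to $T_{r,\vreg}$ into $e^{-\mu}$ times a ring of formal series in the simple roots. This restriction is generated by $1$, because $T_{r,\vreg}$ is transversal to the conjugacy classes. The image of $1$ is $e^{-\mu}\prod_{\alpha>0}(1-\alpha)^{-r-1}$, which generates $\cO e^{-\mu}$ on $T_{r,\vreg}$. By equivariance and adjunction we obtain a nonzero map
\[
  M_P|_{G_{r,\vreg}}\to p_{2*}p_1^*\cO e^{-\mu}.
\]
The target is simple, since the $W$-conjugates of $\cO e^{-\mu}$ are pairwise non-isomorphic. So the map is an isomorphism, and we conclude by (D2).
\end{proof}

\section{Characters of real algebraic groups}

Let $G$ be defined over $\RR$, let $\sG$ be an open subgroup of $G(\RR)$, and let $(\pi,\cH)$ be an irreducible unitary representation of $\sG$. Let $\cH^k$ be its $k$th Sobolev space and $\cH^\infty$ its space of smooth vectors. Let $P_\pi$ be the largest ideal of $U$ that kills $\cH^\infty$. It is $G$-prime. Indeed, if $\pi(J)\neq0$ then $\pi(J)\cH^\infty$ spans a dense subspace of $\cH$, and a closable operator that vanishes on a dense subspace is zero.

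\subsection{Mackey induction}\label{subsec:Mackey}

We again use induction on $\dim G/Z$, over marked groups defined over $\RR$ for which $Z(\RR)$ acts in $\pi$ by $e^\zeta$. We recall the two cases of Mackey's theory; see \cite{Du82}.

In the terminal case, $\pi$ is the tensor product of the Schr\"odinger--Weil representation and an irreducible unitary representation $\sigma$ of a double cover of $\sG\cap L(\RR)$. The factors of $U_\zeta=U(\fl)\otimes A$ act on the corresponding factors of $\pi$. By Harish-Chandra \cite{HC54}, $\sigma$ is killed by an ideal of finite codimension in the center of $U(\fl)$. Moreover, a power of $1+\Delta$, for a positive Laplacian $\Delta\in U(\fl)$, has Hilbert--Schmidt inverse in $\sigma$. The same holds for the harmonic oscillator in $A$. Hence in this case
\begin{equation}\label{eq:terminal real}
  \begin{gathered}
  \text{$P_\pi$ lies in finitely many primitive ideals, and}\\
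  \text{the inclusion $\cH^k\to\cH$ is Hilbert--Schmidt for large $k$.}
  \end{gathered}
\end{equation}

Otherwise choose $V$ over $\RR$ as in Lemma \ref{lem:dichotomy}. Give $\fv^*$ the real structure whose real points $\fv^*_\RR$ are the purely imaginary forms. Then $\pi$ is unitarily induced from an irreducible representation $\sigma$ of the stabilizer $\sH\subset\sG$ of some $\lambda\in\fv^*_\RR$, on which $V(\RR)$ acts by $e^\lambda$. We use the notation of Section \ref{sec:reduction}. The representation $\sigma$ factors through an open subgroup of $G'(\RR)$, so the induction hypothesis applies to it.

The space $\cH$ consists of square-integrable sections of a Hilbert bundle on $\Omega_\RR=\sG\lambda$. Functions $a$ on $\fv_\RR^*$, and in particular elements of $S$, act by multiplication operators $\pi(a)$. Choose generators $f_j$ of $\fd$ and put $f=\sum|f_j|^2$. Then $\Omega_\RR$ is a closed subset of $\{\xi\in\fv^*_\RR:f(\xi)>0\}$.

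\subsection{Regularized characters}

Call an ideal $J$ \textit{summable} for $\pi$ if for every $u\in J$, the operator $\pi(u)\colon\cH^k\to\cH$ is Hilbert--Schmidt for some $k$.

\begin{proposition}\label{prop:summable}
The ideal $P_\pi$ is $G$-primitive, and there is a summable ideal $J$ with $\pi(J)\neq0$.
\end{proposition}

\begin{proof}
The terminal case is \eqref{eq:terminal real}. In the other case, smooth vectors are smooth sections and evaluation at $\lambda$ is continuous on $\cH^\infty$ \cite[\S5]{Po}. This evaluation map $\ev$ has dense image and satisfies $\ev\circ\pi(x)=\sigma'(x)\circ\ev$ for $x\in\fh$. Here $\sigma'$ is the twist of $\sigma$ by the half-density character. Hence for each $j$, the map $\ev\colon\cH^k\to\cH_\sigma^j$ is bounded for large $k$. The twist is an automorphism of $U(\fg')$ commuting with $G'$, so the proposition holds for $\sigma'$.

For an ideal $J\supset\fa$, the image of $J$ in $U/\fm U$ is $\Phi(J)U$. So, as spaces of operators,
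\begin{equation}\label{eq:ev}
  \ev\circ\pi(J)=\sigma'(\Phi(J))\circ\ev\circ\pi(U).
\end{equation}
Since $J$ is $G$-stable, it follows that $\pi(J)=0$ if and only if $\sigma'(\Phi(J))=0$. Thus $P_\pi$ lies over $\Omega$ and $\Phi(P_\pi)=P_{\sigma'}$. By Proposition \ref{prop:bimodules}, $P_\pi$ is $G$-primitive.

Now choose $J\supset\fa$ so that $\Phi(J)$ is summable for $\sigma'$ and $\sigma'(\Phi(J))\neq0$. We claim that $\fd^{2n}J$ is summable for large $n$. This suffices, because $P_\pi$ is $G$-prime and contains neither $\fd$ nor $J$.

Let $\|g\|$ be the Euclidean norm of $(g,g^{-1})$ in a faithful real representation, and put $b(\xi)=1+|\xi|^2$. For $\xi\in\Omega_\RR$, choose semi-algebraically an element $g_\xi\in\sG$ of least norm with $g_\xi\lambda=\xi$. The function $\|g_\xi\|$ is semi-algebraic and locally bounded, and $\xi\mapsto(\xi,1/f(\xi))$ embeds $\Omega_\RR$ as a closed set. So this function has polynomial growth \cite[\S2.6]{BCR}:
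\begin{equation}\label{eq:growth}
  \|g_\xi\|\leq C\,b(\xi)^c\,(1+1/f(\xi))^c.
\end{equation}
Put $\ev_\xi=\ev\circ\pi(g_\xi)^{-1}$. For $v\in\cH^\infty$ we have $\|v\|^2=\int_{\Omega_\RR}\|\ev_\xi v\|^2w(\xi)\,d\xi$. Here $d\xi$ is the Euclidean volume of $\Omega_\RR$, and the Jacobian factor $w(\xi)$ is bounded by a constant times a power of $\|g_\xi\|$.

Let $(u_i)$ be a basis of a finite-dimensional $G$-stable subspace that generates $J$ as a right ideal. By \eqref{eq:ev}, the operators $\ev\circ\pi(u_i)$ are Hilbert--Schmidt on some $\cH^k$. The matrix of $\Ad(g)$ on the $u_i$ and the norm of $\pi(g)$ on $\cH^k$ are polynomially bounded in $\|g\|$. Hence the Hilbert--Schmidt norm of $\ev_\xi\circ\pi(u_i)$ on $\cH^k$ is at most $C\|g_\xi\|^{c_1}$.

For any $m$ we have $b^mu_i\in\sum_ju_jU$. So on a higher Sobolev space the bound improves to $C_m\,b(\xi)^{-m}\|g_\xi\|^{c_1}$, with the same $c_1$. For $a\in\fd^{2n}$ we have $|a|\leq Cf^nb^{c(a)}$. The squared Hilbert--Schmidt norm of $\pi(au_i)$ on that Sobolev space is therefore at most
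\[
  C\int_{\Omega_\RR}f(\xi)^{2n}\,b(\xi)^{2c(a)-2m}\,\|g_\xi\|^{c_2}\,d\xi,
\]
where $c_2$ does not depend on $a$, $n$ or $m$. Choose $n$ so that $f^{2n}$ cancels the pole coming from \eqref{eq:growth}. The integral then converges for large $m$, since a semi-algebraic set has polynomial volume growth. This proves the claim.
\end{proof}

A generalized function $T$ on an open subset of $X(\RR)$, where $X$ is a smooth affine real variety, is \textit{holonomic} if the module $D(X)T$ is holonomic. In the next theorem $\sG$ is Zariski dense in $G$. This is automatic for connected $G$, and can always be arranged by shrinking $G$.

\begin{theorem}\label{thm:regularized}
There is an ideal $J$ with $\pi(J)\neq0$ such that for all $u\in J$, the operators $\pi(u)\pi(\varphi)$ are of trace class and $\Theta_{\pi,u}$ is holonomic. If $\pi(u)\neq0$, then $\Theta_{\pi,u}\neq0$, and an equality $\Theta_{\pi,u}=\Theta_{\pi',u'}$ with another such pair forces $\pi\cong\pi'$.
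\end{theorem}

\begin{proof}
Let $J_1$ be the square of the ideal in Proposition \ref{prop:summable}. Then $\pi(J_1)\neq0$. An element of a summable ideal is Hilbert--Schmidt from a sufficiently high Sobolev space to any given one. So for $u\in J_1$, the operator $\pi(u)\colon\cH^k\to\cH$ is of trace class for large $k$. Since $\pi(\varphi)\colon\cH\to\cH^k$ is bounded and depends continuously on $\varphi$, the generalized function $\Theta_{\pi,u}$ is defined.

By right translation, $\Theta_{\pi,u}$ determines $\tr(\pi(u)\pi(\varphi)\pi(g))$ for all $g$ and $\varphi$. The operators $\pi(g)$ span an ultraweakly dense subspace of $B(\cH)$. If $\pi'\not\cong\pi$, the operators $(\pi\oplus\pi')(g)$ do the same in $B(\cH)\oplus B(\cH')$. So either $\Theta_{\pi,u}=0$ or $\Theta_{\pi,u}=\Theta_{\pi',u'}$ with $\pi'\not\cong\pi$ would give $\pi(u)\pi(\varphi)=0$ for all $\varphi$, and hence $\pi(u)=0$. This proves the last sentence.

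Put $\check\Theta_u(g)=\Theta_{\pi,u}(g^{-1})$. The map $u\mapsto\check\Theta_u$ is $\sG$-equivariant and satisfies $\bR(x)\check\Theta_u=\check\Theta_{ux}$, so it is a map of bimodules. Let $M$ be the $D(G)$-module generated by its image. The kernel of $D(G)\otimes J_1\to M$ is stable under $\sG$, hence under $G$. So $M$ is a finitely generated object of $\cC(G)$, and it contains the $P_\pi$-critical bimodule $J_1/(J_1\cap P_\pi)$. By Corollary \ref{cor:no primitive}, the ideal $J=\{u\in J_1:\check\Theta_u\in M^\hol\}$ is not contained in $P_\pi$.
\end{proof}

\subsection{Characters of trace class representations}

Theorem \ref{thm:criterion} does not apply directly to the character $\Theta_\pi=\Theta_{\pi,1}$ unless $P_\pi$ lies in finitely many primitive ideals. We will use unitarity to show that $\Theta_\pi$ has no contribution from $\partial\Omega$, and then apply Bernstein's method of analytic continuation \cite{Be}.

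Holonomic generalized functions are preserved by external products and by direct images along closed embeddings. They are also preserved by multiplication by a \textit{unit}, by which we mean a nowhere vanishing smooth function $e$ such that $de/e$ is an algebraic form. We need two more criteria.

\begin{lemma}\label{lem:distributions}
Let $T$ be a generalized function on an open subset $O\subset X(\RR)$. Each of the following conditions implies that $T$ is holonomic.
\begin{enumerate}[label=(\alph*)]
\item There are a smooth morphism $p\colon X'\to X$ of affine real varieties and an open set $O'\subset p^{-1}(O)$ of real points such that $p(O')$ contains the support of $T$ and $p^*T|_{O'}$ is holonomic.
\item There is a regular function $f\geq0$ such that $T$ is holonomic on $\{f\neq0\}$, and there is a family $T_s$, holomorphic for $\operatorname{Re}s>0$, with two properties: $T_s\to T$ as $s\to0^+$, and $T_s=f^sT$ on any given relatively compact open set once $\operatorname{Re}s$ is large.
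\end{enumerate}
\end{lemma}

\begin{proof}
(a) Vector fields lift along $p$. So pullback embeds $D(X)T$ in the space of sections of $D(X')p^*T$ killed by vertical vector fields. This space is the lowest cohomology of the direct image of $D(X')p^*T$, which is holonomic by (D2).

(b) Let $T^\circ$ be the restriction of $T$ to $\{f\neq0\}$, and let $E=D(X)[s]\cdot f^sT^\circ$, with $s$ an indeterminate. The module $E/sE$ is holonomic \cite[\S2]{Ka78}. Suppose that $d(s)\in D(X)[s]$ kills $f^sT^\circ$. By the Leibniz rule, $d(s)(f^sT)=f^{s-k}\sum_is^iT^{(i)}$ locally for large $\operatorname{Re}s$, where the $T^{(i)}$ are supported on $\{f=0\}$ and do not depend on $s$. On a given relatively compact set they have finite order, so $d(s)T_s=0$ there for large $\operatorname{Re}s$. By analytic continuation this holds for $\operatorname{Re}s>0$, and in the limit $d(0)T=0$. So $D(X)T$ is a quotient of $E/sE$.
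\end{proof}

\begin{theorem}\label{thm:trace class}
If $\pi$ is of trace class, then $\Theta_\pi$ is holonomic.
\end{theorem}

\begin{proof}
In the terminal case, $g\mapsto\Theta_\pi(g^{-1})$ solves $M_{P_\pi}$, which is holonomic by \eqref{eq:terminal real} and Theorem \ref{thm:criterion}. So let $\pi$ be induced from $\sigma$ as in Section \ref{subsec:Mackey}. Below, $\chi_1,\chi_2,\dots$ denote products of real powers of absolute values of algebraic characters. They are units, and their exact form does not matter. We identify test functions and test densities using Haar measures.

\smallskip
\textit{Step 1: $\sigma$ is of trace class.} The operator $\pi(\varphi)$ has the operator-valued kernel
\[
  k_\varphi(x,x')=\chi_1(x')\int_\sH\varphi(xhx'^{-1})\,\chi_2(h)\,\sigma(h)\,dh,\qquad x,x'\in\sG,
\]
which is smooth in the operator norm. Since $\pi(\varphi)$ is Hilbert--Schmidt, $k_\varphi$ is locally square-integrable in the Hilbert--Schmidt norm. Its derivatives along right-invariant vector fields in $x$ and $x'$ are the kernels of other test functions, so the same holds for them. By the Sobolev lemma, $k_\varphi(1,1)$ is Hilbert--Schmidt. Thus $\sigma$ sends every test function to a Hilbert--Schmidt operator. Every test function is a finite sum of convolutions of test functions \cite{DM}, so $\sigma$ is of trace class.

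By induction $\Theta_\sigma$ is holonomic. Choose the section $\kappa$ of Section \ref{subsec:Fourier} over $\RR$, and put $\bar\sG=\sG/V(\RR)$ and $\bar\sH=\sH/V(\RR)$. Then $\Theta_\sigma(\exp(y)\kappa(q))=e^{\lambda(y)}\vartheta(q)$ for a holonomic generalized function $\vartheta$ on $\bar\sH$.

\smallskip
\textit{Step 2: the partial Fourier transform.} By the closed graph theorem, $\varphi\mapsto\pi(\varphi)$ is continuous in the trace norm. This norm is unchanged when $\varphi$ is translated by $V(\RR)$. So the map extends to functions that are Schwartz along $V(\RR)$ and compactly supported modulo $V(\RR)$. For a test function $\psi$ on $\fv^*_\RR\times\bar\sG\subset X(\RR)$, the operator
\[
  \pi[\psi]=\int_{\bar\sG}\pi\big(\psi(\,\cdot\,,q)\big)\,\pi(\kappa(q))\,dq
\]
is therefore of trace class. The functional $T(\psi)=\tr\pi[\psi]$ is the partial Fourier transform of $\Theta_\pi$. By (D1) it suffices to prove that $T$ is holonomic. Note that $\pi[a\psi]=\pi(a)\pi[\psi]$ for test functions $a$ on $\fv_\RR^*$.

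\smallskip
\textit{Step 3: $T$ is holonomic on $\{f\neq0\}$.} Let $\psi$ be supported there, and choose a test function $a$ on $\{f\neq0\}\subset\fv^*_\RR$ with $a\psi=\psi$. Then $T(\psi)$ is the trace of $\pi(a)\pi[\psi]\pi(a)$. By Step 1, the kernel of this operator on $\Omega_\RR\times\Omega_\RR$ is smooth and compactly supported, with values in trace class operators. So its trace is the integral of the fiberwise trace over the diagonal. Define the regular map $c\colon G\times\bar G\to\fv$ by $x\kappa(q)x^{-1}=\exp(c(x,q))\kappa(xqx^{-1})$. Integrating first over $V(\RR)$ in the formula for the kernel gives
\begin{equation}\label{eq:induced character}
  T(\psi)=\int_{\sG/\sH}\chi_3(x)\int_{\bar\sH}\psi(x\lambda,xqx^{-1})\,e^{-(x\lambda)(c(x,q))}\,\chi_4(q)\,\vartheta(q)\,dq\,dx,
\end{equation}
where the outer integrand is a density on $\sG/\sH$.

Take a real affine subspace of $\fv^*$ through $\lambda$ that is complementary to $T_\lambda\Omega$. Let $\Sigma$ be an affine Zariski neighborhood of $\lambda$ in it, defined over $\RR$ and so small that $\Sigma\cap\overline\Omega=\{\lambda\}$ and the morphism
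\[
  p\colon G\times\Sigma\times\bar G\to X,\qquad(x,\xi,q)\mapsto(x\xi,xqx^{-1}),
\]
is smooth. Conjugation invariance of $\Theta_\pi$ says that
\[
  T(x\xi,xqx^{-1})=\chi_5(x)\,e^{-(x\xi)(c(x,q))}\,T(\xi,q).
\]
By \eqref{eq:induced character}, the restriction of $T$ to $\Sigma(\RR)\times\bar\sG$ is a constant multiple of $\delta_\lambda\boxtimes i_*(\chi_4\vartheta)$, where $i\colon\bar H\to\bar G$ is the inclusion. Hence on $\sG\times\Sigma(\RR)\times\bar\sG$, the pullback $p^*T$ is a unit times $1\boxtimes\delta_\lambda\boxtimes i_*(\chi_4\vartheta)$, and it is holonomic. On $\{f\neq0\}$ the support of $T$ lies in $\Omega_\RR\times\bar\sG$, so Lemma \ref{lem:distributions}(a) applies there.

\smallskip
\textit{Step 4: the boundary.} For any test function $\psi$, choose a test function $a$ on $\fv_\RR^*$ with $a\psi=\psi$, and put
\[
  T_s(\psi)=\tr\big(\pi(af^s)\,\pi[\psi]\big),\qquad\operatorname{Re}s>0.
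\]
This is independent of $a$ and holomorphic in $s$. For large $\operatorname{Re}s$, approximating $af^s$ by smooth functions in a high $C^k$ norm shows that $T_s=f^sT$ on any given relatively compact open set. Finally, $f$ is positive on $\Omega_\RR$. So as $s\to0^+$, the operators $\pi(af^s)$ stay bounded and converge strongly to $\pi(a)$. Since $\pi[\psi]$ is of trace class, $T_s\to T$. Lemma \ref{lem:distributions}(b) now shows that $T$ is holonomic.
\end{proof}

For $\pi$ of trace class, each $\Theta_{\pi,u}$ is a derivative of $\Theta_\pi$. This completes the proof of Theorem \ref{intro:real}.

\end{document}
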